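# The minimax rate of manifold estimation under Gaussian noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, the minimax Hausdorff risk for estimating a compact $d$-dimensional $C^\beta$ submanifold of $\mathbb R^D$ from $n$ points corrupted by Gaussian noise of level $\sigma$. The result holds for every $\beta>1$ and is uniform in $n$, $\sigma$ and $D$. At a fixed noise level the rate is
$$(\log\log n/\log n)^{\beta}+(D/n)^{\beta/(4\beta+2d)}.$$
The estimator runs in polynomial time and allows $\Phi$-mixing latent points. For noncompact manifolds the local rate is $(\log n)^{-\beta/2}$, which closes the gap left by Genovese, Perone-Pacifico, Verdinelli and Wasserman.

## 1. Introduction

We observe
$$Y_i=X_i+\sigma Z_i\in\mathbb R^D,\qquad i=1,\dots,n.$$
The $X_i$ have an unknown law $\mu$ supported on a $d$-dimensional manifold $M$. The $Z_i$ are independent standard Gaussian vectors, independent of the $X_i$, and $\sigma$ is known. The goal is to estimate $M$ in the Hausdorff distance $d_H$.

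Dumont and Le Corff [DL] studied this model when $X_i$ is an unknown function $f_\star$ of a hidden $\Phi$-mixing state. They proved that the image of $f_\star$ can be estimated consistently in $d_H$, and left rates of convergence open. The optimal rate has remained unknown even for independent data.

### Previous results

- **No noise.** The rate is $(\log n/n)^{2/d}$ for $\beta=2$ [GPVW, KZ]. For integer $\beta$ it is $n^{-\beta/d}$ up to logarithms [AL]. Sharp rates are also known for $\beta=2$ under bounded noise that vanishes fast enough [PS].
- **Fixed Gaussian noise.** For possibly noncompact manifolds with $\beta=2$, Genovese et al. [GPVW] proved the lower bound $1/\log n$ and the upper bound $(\log n)^{-1/2+\delta}$. For compact supports, [CGL] obtained $1/\log n$ up to powers of $\log\log n$, even for unknown noise, but with no gain from smoothness. For "$R$-exposed" $C^{2,1}$ manifolds, Fefferman, Ivanov, Lassas and Narayanan [FILN2] reach accuracy $\epsilon$ with about $\exp(C\epsilon^{-2})$ samples.
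- **Small Gaussian noise.** Manifold fitting methods reach accuracy of order $\sigma^2$ at best [FILN1, YSLY, LY]. For fixed $D$, [FILN1] uses about $\sigma^{-d-4}$ samples, gives a heuristic lower bound $\sigma^{-d-2}$, and leaves the optimal number open.

### New results

Fix $d\ge1$, $\beta>1$ and $L\ge1$, and put $\ell=\lceil\beta\rceil-1$. The $C^\beta$ norm controls the derivatives up to order $\ell$, in operator norm, and the $(\beta-\ell)$-Hölder constant of the last one. Let $\mathcal P_D$ consist of the probability measures $\mu$ on $\mathbb R^D$ whose support $M$ satisfies the following.

- **(M1)** $M\subset B(0,L)$.
- **(M2)** For each $z\in M$ there are a $d$-dimensional subspace $T$ and a map $\phi:T\to T^\perp$, with $\phi(0)=0$, $\phi'(0)=0$ and $\|\phi\|_{C^\beta}\le L$, such that $M$ coincides with $\{z+t+\phi(t):t\in T\}$ inside $B(z,1/L)$.
- **(M3)** $\mu$ has a density between $1/L$ and $L$ with respect to the volume on $M$.

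No smoothness of the density is assumed. For $\beta=2$, (M2) amounts to a lower bound on the reach. For independent $X_i$, define
$$R(n,\sigma,D)=\inf_{\hat M}\sup_{\mu\in\mathcal P_D}\mathbb E\,d_H(\hat M,M),$$
where estimators may be randomized. For $k\ge1$ put
$$v=\sigma^2k^{2\beta+d},\qquad \Lambda=(1+\sigma^2k)^k,\qquad s=\min(\sigma,1),$$
$$\boxed{N(k)=(k^d+v\Lambda)\log(ek)+D\,v\min\{\Lambda,\;1+s^dv\}.}$$
The function $N$ is increasing. Let $k_*$ solve $N(k_*)=n$, with $k_*=1$ if $n<N(1)$.

**Theorem 1.** *Let $L\ge L_0(d,\beta)$. There are $c,C>0$, depending only on $(d,\beta,L)$, such that for all $n\ge1$, $\sigma\ge0$ and $D>d$,*
$$c\,k_*^{-\beta}\le R(n,\sigma,D)\le C\,k_*^{-\beta}.$$
*The upper bound also holds for stationary $(X_i)$ whose $\Phi$-mixing coefficients satisfy $\sum_j\Phi_j^{1/2}\le L$.*

The mixing condition is that of [DL]. The estimator uses a number of arithmetic operations and symmetric eigendecompositions that is polynomial in $n$ and $D$, with exponent depending on $(d,\beta,L)$.

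Solving $N(k)=n$ gives the following consequences.

**(a) Fixed $\sigma>0$, any $D$.** For $n\ge3$,
$$R\asymp\min\Big\{1,\ \Big(\frac{\log\log n}{\log n}\Big)^{\beta}+\Big(\frac Dn\Big)^{\beta/(4\beta+2d)}\Big\}.$$
In particular, the lower bound $1/\log n$ of [GPVW] does not hold for compact manifolds. For $C^{2,1}$ manifolds and fixed $D$, accuracy $\epsilon$ takes $\exp(\Theta(\epsilon^{-1/3}\log(1/\epsilon)))$ samples, with no exposedness assumption.

**(b) Accuracy $\sigma^2$.** For $\beta=2$ and small $\sigma$, the number of samples necessary and sufficient for accuracy of order $\sigma^2$ is of order $(D+\log(1/\sigma))\,\sigma^{-d-2}$. This answers the question in [FILN1].

**(c) Fixed $D$, any $\sigma$.** With $r_n=\log n/n$, there are four regimes.

| Noise level | Minimax risk |
|---|---|
| $\sigma\le r_n^{\beta/d}$ | $r_n^{\beta/d}$ |
| $r_n^{\beta/d}\le\sigma\le r_n^{1/(2\beta+d-2)}$ | $(\sigma^2r_n)^{\beta/(2\beta+d)}$ |
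| $r_n^{1/(2\beta+d-2)}\le\sigma\le(\log n)^{-1/2}$ | $\big(\sigma^2/\log(e\sigma^{2\beta+d-2}/r_n)\big)^{\beta/2}$ |
| $\sigma\ge(\log n)^{-1/2}$ | $\min\{1,\log(1+\sigma^2\log n)/\log n\}^{\beta}$ |

For noncompact manifolds we use the local Hausdorff loss on $W=B(0,1)$:
$$\min\Big\{1,\ \max\Big(\sup_{z\in M\cap W}\operatorname{dist}(z,\hat M),\ \sup_{z\in \hat M\cap W}\operatorname{dist}(z,M)\Big)\Big\}.$$
This is the truncated loss of [GPVW], modified so that it does not jump when $M$ grazes $\partial W$.

**Theorem 2.** *Fix $D>d$, $\sigma>0$ and $L\ge L_0(d,\beta)$. Assume (M2) and (M3) only on $M\cap B(0,2)$. The minimax risk for the local loss is of order $(\log n)^{-\beta/2}$. If (M1) also holds, it is $O((\log\log n/\log n)^\beta)$. Both upper bounds hold under the mixing condition.*

Thus for $\beta=2$ it is the lower bound of [GPVW] that is sharp.

In the model of [DL] with $f_\star$ a $C^\beta$ embedding, Theorem 1 covers closed latent manifolds, and Theorem 2 gives a rate away from a boundary. We estimate the image of $f_\star$, not its parametrization, and we do not treat unknown $\sigma$ or $\beta$. Our estimator is a finite set. Replacing it by a nearly closest manifold of the class costs at most a factor 3 in risk.

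### Ideas and credit

We keep a point $x$ if there are localized signed weights on the latent points that reproduce polynomials at $x$. This is a linear feasibility problem in a bounded number of local moments, and it needs no tangent space estimate. One polynomial kernel estimates these moments optimally at every noise level. Two principal component steps, one global and one local, give the dependence on $D$.

Cancelling Gaussian noise with imaginary noise is due to Stefanski [St]. A preliminary global PCA appears in [FILN1]. The benefit of compact support in deconvolution was observed in [Me, WY]. Our lower bounds use the empty-cell argument of [KZ], oscillating pairs as in [GPVW], and a cyclic symmetry like that in [BNR].

Below, $c$, $C$ and $O(\cdot)$ depend only on $(d,\beta,L)$. The integer $k$ exceeds a large constant $k_0$, and
$$\epsilon=k^{-\beta},\qquad \eta=k\epsilon,\qquad \nu=nk^{-d}.$$
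We often use that $\Lambda\le e^{k^2\sigma^2}$.

## 2. The upper bound

We show that risk $C\epsilon$ is attainable when $k\ge k_0$ is odd and $n\ge N(ak)$, for a large constant $a$. This suffices, because the estimator $\{0\}$ handles bounded $k_*$.

Since $v(ak)\ge av(k)$ and $\Lambda(ak)\ge\Lambda(k)^a$, we have
$$n\ge a(k^d+v\Lambda^a)\log k,\qquad n\ge a(D+\log k)\,v\min\{\Lambda^a,1+s^dv\}.\tag{1}$$
The constants $a$ and $k_0$ are chosen last, and no other constant depends on them. "With high probability" (w.h.p.) means with probability at least $1-Ck^{-b_0}$. The constant $b_0$ is fixed in §2.2, and the statements before that point hold for any $b_0$.

### 2.1 Preparations

Divide the data by $8L$. Then $M\subset B(0,1/8)$, with a new constant $L$ in (M2) and (M3), and the noise level is some $\sigma'\le\sigma/8$.

If $Z_i'$ is fresh standard Gaussian noise, the two vectors $Y_i\pm\sigma'Z_i'$ have independent noises of level $\sqrt2\sigma'$. Split twice in this way and then add more noise. We obtain three samples $Y_i^{(1)},Y_i^{(2)},Y_i^{(3)}$ with the same $X_i$ and independent noises of level $\sigma$.

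By (M2) and (M3), $\mu(B(z,r))\asymp r^d$ for $z\in M$ and $r\le1$. The number of $X_i$ in a set of mass $p$ lies in $[np/2,3np/2]$ with probability at least $1-2e^{-cnp}$. This is Chernoff's bound, or [Sa, Theorem 2] in the mixing case.

Let $\delta_0$ be the constant of Lemma 4 below, which depends only on $d$ and $\ell$. Apply the bound to the balls of radii $r$ and $2r$ centred on $r$-nets of $M$, for dyadic $r\in[\delta_0/(4k),1]$. There are $O(k^d)$ such balls, and $\nu\ge a\log k$. So w.h.p.
$$c\,nr^d\le\#\{i:|X_i-z|\le r\}\le C\,nr^d\qquad(z\in M,\ \delta_0/k\le r\le1).\tag{2}$$
From now on the $X_i$ are fixed points satisfying (2). We make no further use of their joint law.

### 2.2 Reduction to bounded dimension

**Lemma 3.** *Let $x_1,\dots,x_{n'}$ be fixed vectors of norm at most 1 in a space of dimension at most $D$, observed as $y_i=x_i+\sigma Z_i$. Let $t\ge D$, and let $\tau>0$ satisfy $\tau\ge C\sigma^2(\sqrt{n't}+t)$. Let $V$ be spanned by the eigenvectors of $H=\sum y_iy_i^\top-n'\sigma^2I$ with eigenvalue above $2\tau$. With probability at least $1-Ce^{-t}$,*
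$$\dim V\le 2n'/\tau,\qquad \sum_i\langle e,x_i\rangle^2\le6\tau\quad\text{for all unit } e\perp V.$$

*Proof.* Let $\mathbf X,\mathbf Z$ have rows $x_i,Z_i$. Let $P$ project onto the range of $\mathbf X$, which has dimension at most $D$. With the stated probability,
$$\|\mathbf Z^\top\mathbf Z-n'I\|\le C(\sqrt{n't}+t),\qquad \|P\mathbf Z\|^2\le Ct,$$
by [V, Theorems 4.4.5 and 4.6.1]. For unit $e$,
$$2\sigma|\langle\mathbf Xe,\mathbf Ze\rangle|\le\tfrac12|\mathbf Xe|^2+2\sigma^2\|P\mathbf Z\|^2.$$
Hence $\frac12\mathbf X^\top\mathbf X-\tau I\preceq H\preceq\frac32\mathbf X^\top\mathbf X+\tau I$. The left inequality gives the second claim. The right inequality and $\operatorname{tr}\mathbf X^\top\mathbf X\le n'$ give the first. ∎

Apply the lemma to $Y^{(1)}$ with $t=D+b_0\log k$ and $\tau=\lambda n$, for a small constant $\lambda$. This is allowed because (1) implies $n\ge a(D+\log k)\max(\sigma^2,\sigma^4)$. Call the resulting space $S$. Its dimension $m$ is at most $m_0=2/\lambda$. We claim that
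$$|P_S(z-z')|\ge\tfrac12|z-z'|\qquad(z,z'\in M).\tag{3}$$

Let $r$ be a small constant. If $\langle e,z\rangle\ge r^2$ for some $z\in M$ and unit $e\perp S$, then (2) gives $\sum\langle e,X_i\rangle^2\ge cnr^{2d+4}$. This is impossible for small $\lambda$. So $M$ lies within $r^2$ of $S$, and every secant of length at least $r$ has its unit direction within $2r$ of $S$.

A shorter secant has the form $t+\phi(t)$ in a chart. Its direction is within $Cr^{\min(\beta-1,1)}$ of that of the secant $t'+\phi(t')$ with $t'=rt/|t|$, which has length at least $r$. This proves (3) for small $r$.

We condition on $S$ and identify it with $\mathbb R^m$. Let $\mathcal G\subset S\cap B(0,1/4)$ be a grid of at most $Ck^{\beta m_0}$ points that is an $\epsilon$-net of $S\cap B(0,1/8)$. Fix $b_0=\beta(m_0+1)$. Events that hold w.h.p. for each $x\in\mathcal G$ then hold simultaneously with probability $1-C\epsilon$.

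For $x\in\mathcal G$, put $y_i=P_SX_i-x$, and let $z_x\in M$ minimize $|P_Sz-x|$. By (3),
$$|P_Sz_x-x|\le|y_i|\le\tfrac12,\qquad |X_i-z_x|\le4|y_i|.\tag{4}$$
Summing (2) over dyadic shells around $z_x$ gives
$$\sum_i(1+|y_i|/r)^{-d-1}\le Cnr^d\qquad(1/k\le r\le1).\tag{5}$$

### 2.3 Local geometry

Fix $z\in M$ with tangent space $T$. By (3), $|P_St|\ge|t|/2$ on $T$. So there is a linear map $J:\mathbb R^D\to T$ with $J=JP_S$, $J|_T=\mathrm{id}$ and $\|J\|\le2$. For a polynomial $f$ on $T$, put $\|f\|=\sup_{|u|\le1/4}|f(u)|$.

**Lemma 4.** *There is a polynomial map $Q:T\to\mathbb R^D$ of degree at most $\ell$, with $Q(0)=0$ and coefficients of norm at most $C$, such that*
$$|z'-z-Q(J(z'-z))|\le C|z'-z|^\beta\qquad(z'\in M),\tag{6}$$
$$\operatorname{dist}(z+Q(t),M)\le C|t|^\beta\qquad(|t|\le c).\tag{7}$$
*There are also $O(1)$ balls $B_j\subset B(z,1/(2k))$ of radius $\delta_0/k$, centred on $M$, with the following property. For every polynomial $f$ of degree at most $\ell^2$, some $j$ satisfies*
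$$|f(kJ(z'-z))|\ge\|f\|/2\qquad\text{for all }z'\in B_j.\tag{8}$$

*Proof.* Let $\gamma(t)=t+\phi(t)$, and let $\Gamma$ be its Taylor polynomial of degree $\ell$. Then $\gamma=\Gamma+O(|t|^\beta)$ and $J\Gamma(t)=t+O(|t|^2)$. Formal inversion gives a polynomial map $\theta$ with bounded coefficients such that $\theta(J\Gamma(t))=t+O(|t|^{\ell+1})$.

Let $Q$ be $\Gamma\circ\theta$ truncated at degree $\ell$. Since $\ell+1\ge\beta$, for small $t$ we have
$$Q(t)=\gamma(\theta(t))+O(|t|^\beta),\qquad Q(J\gamma(t))=\gamma(t)+O(|t|^\beta).$$
This proves (7), and (6) near $z$. For $|z'-z|\ge c$, (6) holds because $\deg Q\le\beta$.

Take a $\delta_0$-net $(u_j)$ of $\{u\in T:|u|\le1/4\}$, and centre $B_j$ at $z+\gamma(u_j/k)$. For large $k$, every $z'\in B_j$ satisfies $|kJ(z'-z)-u_j|\le3\delta_0$. A polynomial $f$ of degree at most $\ell^2$ is $C_{d,\ell}\|f\|$-Lipschitz on the unit ball. So (8) holds for small $\delta_0$, with $u_j$ nearest to a maximizer of $|f|$. ∎

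### 2.4 Estimating local moments

For odd $k$, the function
$$\kappa(t)=\frac{\sin(k\arcsin t)}{kt}$$
is a polynomial of degree $k-1$. It satisfies $|\kappa(t)|\le\min(1,1/(k|t|))$ on $[-1,1]$, and $\kappa(t)\ge2/\pi$ for $|t|\le1/k$.

Fix an integer $\rho\ge d+1+\beta\ell$ and define
$$K(y)=\prod_{j=1}^m\kappa(y_j)^{2(\rho+\ell^2+\ell)},\qquad G_\alpha(y)=(ky)^\alpha K(y)\quad(|\alpha|\le\ell^2+\ell).$$
Here and in the next lemma, $y_j$ denotes a coordinate. On real arguments $K\ge0$, and $K\ge c$ on $B(0,1/k)$.

**Lemma 5.** *For real $|y|\le1/2$ and $\zeta\in\mathbb C^m$, put $U=(1+k|y|)^{-\rho}(1+|\zeta|)^{C_0k}$, with $C_0$ a suitable constant. Then*
$$|G_\alpha(y+\zeta)|\le CU,\qquad |G_\alpha(y+\zeta)-G_\alpha(y)|\le Ck|\zeta|\,U.$$

*Proof.* By Bernstein's inequality, a polynomial of degree $r$ bounded by 1 on $[-1,1]$ is bounded at $w\in\mathbb C$ by $\max_\pm|w\pm\sqrt{w^2-1}|^r$. If $w$ is within distance $u$ of $[-1/2,1/2]$, this is at most $(1+Cu)^r\le(1+u)^{Cr}$.

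The polynomials $G_\alpha$ and $(ky_j)^\rho G_\alpha$ have degree $O(k)$ and are bounded by $C$ on $[-1,1]^m$. Applying the inequality in each variable gives
$$(1+k|y+\zeta|)^\rho\,|G_\alpha(y+\zeta)|\le C(1+|\zeta|)^{Ck}.$$
Since $1+k|y|\le(1+k|y+\zeta|)(1+|\zeta|)^k$, the first claim follows. It implies the second when $|\zeta|\ge1/k$. For $|\zeta|<1/k$, apply the Schwarz lemma to $w\mapsto G_\alpha(y+w\zeta/(k|\zeta|))-G_\alpha(y)$ on the unit disc. ∎

Draw fresh standard Gaussian vectors $Z_i'$ in $S$, and compute
$$\hat G_{i\alpha}=\operatorname{Re}G_\alpha\big(P_SY_i^{(3)}-x+\mathrm i\sigma Z_i'\big)=\operatorname{Re}G_\alpha(y_i+\sigma W_i).$$
The $W_i$ are independent complex Gaussian vectors, each invariant in law under multiplication by $e^{\mathrm i\theta}$.

**Lemma 6.** *There is a constant $b$ such that for each $x\in\mathcal G$, w.h.p., all $\alpha$ satisfy*
$$\Big|\frac1\nu\sum_i(\hat G_{i\alpha}-G_\alpha(y_i))\Big|\le\eta,\qquad \Big|\frac1\nu\sum_i(\hat G_{i\alpha}-G_\alpha(y_i))(X_i-z_x)\Big|\le\epsilon,\tag{9}$$
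$$\sum_i\hat G_{i\alpha}^2\le C\nu\Lambda^b.\tag{10}$$

*Proof.* **Step 1.** For each $\delta>0$ there is $b$ such that
$$(1+\sigma t)^{2C_0k}\le e^{\delta t^2}\Lambda^b\qquad(t\ge0).\tag{11}$$
If $k\sigma^2\le1$, use $2C_0k\sigma t\le\delta t^2+C_0^2k^2\sigma^2/\delta$ and $k^2\sigma^2\le2\log\Lambda$. If $k\sigma^2>1$, then $1+\sigma t\le\sigma\sqrt k\,(1+t/\sqrt k)$. The left side of (11) is then at most $\Lambda^{C_0}e^{\delta t^2+C_0^2k/\delta}$, and $k\le2\log\Lambda$.

**Step 2.** Put
$$\omega_i=(1+k|y_i|)^{-d-1},\qquad \xi_i=(1+|W_i|)^2(1+\sigma|W_i|)^{2C_0k}.$$
Then $\omega_i\le1$, and $\sum\omega_i\le C\nu$ by (5). We claim that w.h.p.
$$\sum_i\omega_i\xi_i\le C\nu\Lambda^b.\tag{12}$$

Suppose first that $\nu\ge k^{\beta-1}$. Take $r=2+2b_0/(\beta-1)$ and $\delta=1/(4r)$ in (11). Then $\xi_i/\Lambda^b$ has bounded $r$-th moment. The Marcinkiewicz–Zygmund inequality bounds the $L^r$ norm of $\sum\omega_i(\xi_i-\mathbb E\xi_i)$ by $C\sqrt\nu\,\Lambda^b$. So (12) fails with probability at most $C\nu^{-r/2}\le Ck^{-b_0}$.

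Suppose next that $\nu<k^{\beta-1}$. Since $n\ge v$, we have $(k\sigma)^2\le k^{1-\beta}$. Since $n\le k^{d+\beta}$, w.h.p. $\max_i|W_i|\le C\sqrt{\log k}$, and hence $\xi_i\le C(1+|W_i|)^2$ for all $i$. Jensen's inequality gives
$$\mathbb E\exp\Big(c\sum_i\omega_i(1+|W_i|)^2\Big)\le e^{C\nu}.$$
Now (12) follows from Markov's inequality and $\nu\ge a\log k$.

**Step 3.** Lemma 5 and (12) give (10). For (9), condition on all the $|W_i|$. The differences $\hat G_{i\alpha}-G_\alpha(y_i)$ remain independent. They have mean zero, by phase invariance and the mean value property of holomorphic functions.

By Lemma 5 and (4), each difference is bounded by $Ck\sigma\omega_i\sqrt{\xi_i}$, and so is its product with $k(X_i-z_x)$. Hoeffding's inequality holds in Hilbert space with dimension-free constants [P, Theorem 3.5]. By (12), both sums are therefore w.h.p. at most
$$Ck\sigma\sqrt{\nu\Lambda^b\log k}=C\nu\eta\sqrt{v\Lambda^b\log k/n}.$$
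By (1), this is at most $\nu\eta$ for large $a$. ∎

### 2.5 The test

**Accept** $x\in\mathcal G$ if there is a polynomial $q(y)=\sum_{|\alpha|\le\ell^2}q_\alpha y^\alpha$ with all $|q_\alpha|\le A$ such that
$$\frac1\nu\sum_{i,\alpha}q_\alpha\hat G_{i\alpha}=1,\qquad\Big|\frac1\nu\sum_{i,\alpha}q_\alpha\hat G_{i,\alpha+\alpha'}\Big|\le A\eta\quad(1\le|\alpha'|\le\ell).\tag{13}$$
The constant $A$ is fixed in the next proof. This is a linear feasibility problem of bounded size.

For any $q$, define the observable and the ideal weights
$$\hat w_i=\nu^{-1}\sum_\alpha q_\alpha\hat G_{i\alpha},\qquad w_i=\nu^{-1}K(y_i)q(ky_i).$$
If $q$ has bounded coefficients, Lemma 5 and (5) give
$$\sum_i|w_i|(1+k|y_i|)^{\beta\ell}\le C.\tag{14}$$

**Lemma 7.** *Assume (9).*

1. *If $|P_Sz_x-x|\le\epsilon$, then $x$ is accepted.*
2. *If $x$ is accepted, then $|P_Sz_x-x|\le C\epsilon$, and every feasible $q$ satisfies $|\sum_i\hat w_i(X_i-z_x)|\le C\epsilon$.*

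*Proof.* Write $z=z_x$ and use $J,Q$ from Lemma 4. Put $t_0=J(x-z)$ and $t_i=J(X_i-z)=t_0+Jy_i$. Note that $|t_0|\le2|P_Sz-x|$. By (4) and (6),
$$X_i-z=Q(t_i)+O\big(\epsilon(k|y_i|)^\beta\big).\tag{15}$$

*Part 1.* On polynomials of degree at most $\ell^2$ on $T$, consider the form
$$\langle f,g\rangle=\nu^{-1}\sum_iK(y_i)f(kt_i)g(kt_i).$$
Each $B_j$ contains at least $c\nu$ latent points, and these have $|y_i|\le1/k$. So (8) gives $\langle f,f\rangle\ge c\|f\|^2$. Hence there is $g$ with $\|g\|\le C$ and $\langle f,g\rangle=f(0)$ for all $f$.

Take $q(y)=g(kt_0+Jy)$, which has bounded coefficients. Its ideal weights satisfy $\sum w_if(kt_i)=f(0)$. In particular $\sum w_i=1$.

By (15) and the hypothesis, $ky_i=kP_SQ(t_i)+O(\eta(1+k|y_i|)^\beta)$. So for $1\le|\alpha'|\le\ell$,
$$(ky_i)^{\alpha'}=(kP_SQ(t_i))^{\alpha'}+O\big(\eta(1+k|y_i|)^{\beta\ell}\big).$$
The main term is a polynomial in $kt_i$ of degree at most $\ell^2$ that vanishes at zero. By (14), $\sum w_i(ky_i)^{\alpha'}=O(\eta)$.

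By (9), passing to estimated moments changes these sums by $O(\eta)$. After dividing $q$ by a factor $1+O(\eta)$, we obtain (13) for a suitable constant $A$.

*Part 2.* By (9) and (13),
$$\sum w_i=1+O(\eta),\qquad\sum w_iy_i^{\alpha'}=O(\epsilon)\quad(1\le|\alpha'|\le\ell).\tag{16}$$
In particular $\sum|w_i|\ge1/2$. With (14) and (4), this forces $|P_Sz-x|\le C/k$, and so $|t_0|\le C/k$.

Let $u=\sum w_i(X_i-z)$. Expand $Q(t_0+Jy_i)$ in powers of $y_i$. The constant term is $O(1/k)$ and the other coefficients are bounded. So (14)–(16) give
$$u=Q(t_0)+O(\epsilon).$$
By (7), some $z'\in M$ satisfies $|z+u-z'|\le C\epsilon$. On the other hand, (16) gives
$$P_Su=\sum w_i(y_i+x-P_Sz)=x-P_Sz+O(\epsilon).$$
Thus $|P_Sz'-x|\le C\epsilon$. By the definition of $z$, also $|P_Sz-x|\le C\epsilon$. Now (3) gives $|z-z'|\le C\epsilon$, and so $|u|\le C\epsilon$. The second bound in (9) lets us replace $w_i$ by $\hat w_i$. ∎

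### 2.6 The remaining coordinates

The accepted points estimate $P_SM$. We lift them to $\mathbb R^D$ by weighted averaging. When $D$ is large, we first discard the directions that carry only noise.

**Lemma 8.** *For each $x\in\mathcal G$ one can compute from $Y^{(2)}$ a subspace $V_x\subset S^\perp$ such that, if $|P_Sz_x-x|\le1/(2k)$, then w.h.p.*
$$\operatorname{dist}(z_x,S\oplus V_x)\le C\epsilon,\qquad v\Lambda^b\dim V_x\le n.$$

*Proof.* If $Dv\Lambda^b\le n$, take $V_x=S^\perp$.

Otherwise (1) gives $a\min\{\Lambda^a,1+s^dv\}<\Lambda^b$. For $a\ge e^b$, this shows that the minimum is $1+s^dv$, and that $\Lambda>e$. Hence $k\sigma>1$, $s\ge1/k$, and
$$k^{2\beta-2}\le\sigma^2k^{2\beta}\le s^dv\le\Lambda^b.$$
So $k$ is bounded by a fixed power of $\Lambda$. For large $a$, (1) therefore yields
$$n\ge2k^{2\beta+d}v\Lambda^b,\qquad n\ge a(D+\log k)\,v(1+s^dv).\tag{17}$$

Let $I=\{i:|P_SY_i^{(2)}-x|\le2\sigma\}$. Indices enter $I$ independently, with probability at most $C(1+|y_i|/\sigma)^{-d-1}$. If $X_i$ lies in one of the balls $B_j$ of Lemma 4 at $z_x$, then $|y_i|\le1/k<\sigma$, and this probability is at least $c$. By (2), (5) and Chernoff's bound, w.h.p. $|I|\le Cns^d$ and $I$ contains at least $c\nu$ indices from each $B_j$.

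The noise in $S^\perp$ is independent of $I$. Apply Lemma 3 to $(P_{S^\perp}Y_i^{(2)})_{i\in I}$ with $\tau=\nu\epsilon^2$ and $t=D+b_0\log k$. Its hypothesis follows from the second part of (17). The resulting space $V_x$ has dimension at most $2k^{2\beta+d}$, so the first part of (17) gives the dimension claim.

For a unit vector $e\perp S\oplus V_x$, we have $\sum_{i\in I}\langle e,X_i\rangle^2\le6\nu\epsilon^2$. So each $B_j$ contains a latent point with $|\langle e,X_i\rangle|\le C\epsilon$. By (6), the polynomial $f(u)=\langle e,z_x+Q(u/k)\rangle$ is $O(\epsilon)$ at the corresponding points $kJ(X_i-z_x)$. By (8),
$$|\langle e,z_x\rangle|=|f(0)|\le\|f\|\le C\epsilon.\qquad∎$$

**The estimator.** For each accepted $x$, take the feasible $q$ of least Euclidean norm and put
$$\hat z(x)=x+P_{V_x}\sum_i\hat w_iY_i^{(3)}.$$
Let $\hat M$ be the set of these points. If $\dim S>m_0$, or if $\hat M$ is empty or not contained in $B(0,1)$, output $\{0\}$ instead. The loss is then always bounded.

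Since $\sum\hat w_i=1$,
$$\hat z(x)-z_x=(x+P_{V_x}z_x-z_x)+P_{V_x}\sum_i\hat w_i(X_i-z_x)+\sigma\sum_i\hat w_iP_{V_x}Z_i^{(3)}.$$
The first two terms are $O(\epsilon)$ by Lemmas 7 and 8.

The weights and $V_x$ are independent of the vectors $P_{S^\perp}Z_i^{(3)}$. So the third term is conditionally a centred isotropic Gaussian vector in $V_x$. By (10), its variance per coordinate is at most
$$C\sigma^2\Lambda^b/\nu=C\epsilon^2v\Lambda^b/n.$$
Its squared norm is therefore w.h.p. at most $C\epsilon^2v\Lambda^b(\dim V_x+\log k)/n$. This is at most $C\epsilon^2$, by Lemma 8 and (1).

Thus, with probability $1-C\epsilon$, every accepted $x$ satisfies $|\hat z(x)-z_x|\le C\epsilon$.

Conversely, let $z\in M$ and choose $x\in\mathcal G$ within $\epsilon$ of $P_Sz$. Then $x$ is accepted by Lemma 7, and $|z-z_x|\le4\epsilon$ by (3). Hence $\mathbb E\,d_H(\hat M,M)\le C\epsilon$.

Finally, $k\le n$, so the grid has polynomial size and the running time is as claimed. ∎

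## 3. The lower bound

Put $H=\min\{\Lambda^{1/4},1+s^dv\}$.

**Proposition 9.** *For integer $k\ge k_0$, we have $R\ge c\epsilon$ whenever*
$$n\le c\max\{k^d\log k,\ (D+\log k)\,vH,\ \Lambda^{1/8}\}.$$

We first deduce the lower bound of Theorem 1. Let $a\ge4$ be a large constant and take $k=\lceil\max(k_0,ak_*)\rceil$. Then
$$n\le N(k/a)\le a^{-1}\big[(k^d+v\Lambda^{1/a})\log(ek)+DvH\big].$$
If $\Lambda^{1/a}\le e(1+s^dv)$, then $\Lambda^{1/a}\le eH$.

Otherwise $\Lambda>e$, so $k\sigma>1$, and $\Lambda^{1/a}\ge s^dv\ge\sigma^2k^{2\beta}\ge k^{2\beta-2}$. In that case
$$v\Lambda^{1/a}\log(ek)\le\sigma^2k^{2\beta}\,k^{d+1}\Lambda^{1/a}\le\Lambda^{C/a}\le\Lambda^{1/8}.$$
In both cases Proposition 9 applies for large $a$, and it gives $R\ge ck_*^{-\beta}$.

We prove the proposition by three constructions. Each starts from the uniform measure on a fixed smooth closed hypersurface of $\mathbb R^{d+1}\subset\mathbb R^D$. It pushes this measure forward by a map $\mathrm{id}+F$ with $\|F\|_{C^\beta}\le C_{d,\beta}$ and $\|F\|_{C^1}=O(\eta)$. Each image lies in a subspace of dimension at most $d+2$. By the inverse function theorem, it belongs to $\mathcal P_D$ when $L\ge L_0(d,\beta)$ and $k\ge k_0$.

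In §3.1 and §3.2, the hypersurface bounds a smooth convex body and contains the flat disc $\{(u,0):u\in\mathbb R^d,\ |u|\le3\}$. The smooth cutoff $\chi$ is supported in the unit ball of $\mathbb R^d$ and equals 1 on $B(0,1/2)$.

### 3.1 Empty cells: $n\le ck^d\log k$

Noise can be simulated, so we may take $\sigma=0$. Choose at least $ck^d$ disjoint balls $B(u_j,1/k)\subset B(0,2)$. Independently for each ball, with probability $1/2$, raise the disc by the bump $\epsilon\chi(k(u-u_j))$.

Each ball has mass $O(k^{-d})$. So the expected number of balls containing no sample is at least $ck^{d/2}$. The events that different balls are empty are negatively correlated. By Chebyshev's inequality, some ball is empty with probability at least $1/2$.

Given the data and all other bumps, the bump on the first empty ball is present with probability $1/2$. Toggling it moves $M$ by at least $\epsilon/2$ in $d_H$. The Bayes risk is therefore at least $\epsilon/8$.

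### 3.2 Wave packets: $n\le c(D+\log k)vH$

Here $\sigma>0$. Choose a real Schwartz function $\psi$ on $\mathbb R^d$ with Fourier transform supported in $\{1\le|\xi|\le2\}$ and with $\Delta\psi(0)=1$. Put
$$h(u)=\epsilon k^{-2}\Delta[\chi(u)\psi(ku)].$$
Then $h(0)=\epsilon$, and the derivatives of $h$ of order $j$ are $O(\epsilon k^j)$. Also $|h(u)|\le C\epsilon(1+k|u|)^{-d-1}$, so
$$\|h\|_2^2\le C\epsilon^2k^{-d}=C\sigma^2/v.$$

The alternatives move $(u,0)$ to $(u,h(u-u_j)e)$. The centres $u_j$ form a maximal $k^{-1/2}$-separated subset of the unit ball. The directions $e$ form a maximal $1/2$-separated subset of the unit sphere of $\mathbb R^{D-d}$. The logarithm of the number of alternatives is at least $c(D+\log k)$.

The peak $(u_j,\epsilon e)$ of one alternative is at distance at least $\epsilon/4$ from every other alternative. Indeed, the latter is locally a graph of slope $o(1)$ whose height at $u_j$ is either $o(\epsilon)$ or $\epsilon e'$ with $|e-e'|\ge1/2$.

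Let $p_0$ be the density of one observation under the unperturbed measure, and $p_1$ its density under an alternative. By Fano's inequality it suffices to prove
$$\mathrm{KL}(p_1\|p_0)\le \frac C{vH}.\tag{18}$$
Convexity gives $\mathrm{KL}\le C\|h\|_2^2/\sigma^2\le C/v$. This proves (18) when $k\sigma\le1$, because then $H\le e$. Assume now that $k\sigma>1$.

Write $y=(y',y'')\in\mathbb R^d\times\mathbb R^{D-d}$. Let $g$ denote the $N(0,\sigma^2I)$ density in either factor. Put $\bar p=1_{B(0,3)}*g$ and $h_j=h(\cdot-u_j)$. If $c_0$ is the density of the unperturbed measure, then $p_0(y)\ge c_0\bar p(y')g(y'')$. The generating function of the Hermite polynomials gives
$$p_1(y)-p_0(y)=c_0\,g(y'')\sum_{r\ge1}\frac{\mathrm{He}_r(\langle y'',e\rangle/\sigma)}{r!\,\sigma^r}\,(h_j^r*g)(y').$$
By their orthogonality,
$$\mathrm{KL}(p_1\|p_0)\le\int\frac{(p_1-p_0)^2}{p_0}\le c_0\sum_{r\ge1}\frac1{r!\,\sigma^{2r}}\int\frac{(h_j^r*g)^2}{\bar p}.\tag{19}$$

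*The term $r=1$.* Write
$$h=\epsilon(\Delta\psi)(k\,\cdot)-\epsilon k^{-2}\Delta[(1-\chi)\psi(k\,\cdot)].$$
After convolution with $g$, the first part has $L^1$ norm at most $C\epsilon k^{-d}e^{-k^2\sigma^2/4}$. To see this, rescale by $k$ and note that the Fourier transform lives on $1\le|\xi|\le2$. There the derivatives of $e^{-k^2\sigma^2|\xi|^2/2}$ up to order $d+1$ are $O(e^{-k^2\sigma^2/4})$.

For the second part, move $\Delta$ onto $g$, and use $\|\Delta g\|_1\le C/\sigma^2$ and the rapid decay of $\psi$. Together these bounds give
$$\|h*g\|_1\le C\epsilon k^{-d}(\Lambda^{-1/4}+1/v).$$
Since $|h_j*g|\le C\epsilon\bar p$, the term $r=1$ in (19) is at most $Cv^{-1}(\Lambda^{-1/4}+1/v)$.

*The terms $r\ge2$.* For $|u|\le2$, Jensen's inequality gives
$$\bar p(y')\ge\int_{B(u,s)}g(y'-u')\,du'\ge cs^dg(y'-u).$$
Hence $h_j^2*g\le Cs^{-d}\|h\|_2^2\,\bar p$. Since $|h|\le C\epsilon\le C\sigma$, these terms sum to at most
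$$C\sigma^{-4}s^{-d}\|h\|_2^4\le \frac{C}{s^dv^2}.$$
Finally $s^dv\ge1$ when $k\sigma>1$, so (18) follows.

### 3.3 Cogwheels: $n\le c\Lambda^{1/8}$

**Lemma 10.** *Let $F:\mathbb C\to L^1$ be entire with period $2\pi/k$. Suppose that for some $t>0$ with $e^{kt/2}\ge2$, we have $\|F(\theta\pm\mathrm it)\|_1\le e^{kt/2}$ for all real $\theta$. Then $\|F(0)-F(\pi/k)\|_1\le8e^{-kt/2}$.*

*Proof.* By shifting the contour, the Fourier coefficient of $e^{\mathrm ijk\theta}$, $j\ne0$, has norm at most $e^{-(|j|-1/2)kt}\le e^{-|j|kt/2}$. Sum over $j$. ∎

Let $U$ be uniform on the unit sphere of $\mathbb R^{d+1}$, and put
$$X=\big(1+\epsilon\operatorname{Re}(U_1+\mathrm iU_2)^k\big)\,U.$$
Let $R_\theta$ rotate the first two coordinates by the angle $\theta$. The law of $X$ is invariant under $R_{2\pi/k}$, and $R_{\pi/k}$ reverses the sign of the perturbation. The supports of $X$ and $R_{\pi/k}X$ are at Hausdorff distance at least $\epsilon$, as the point $(1+\epsilon,0,\dots,0)$ shows.

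Let $F(\theta)=\mathbb E\,g(\cdot-R_\theta X)$. This extends to an entire $L^1$-valued function. For real vectors $x,x'$,
$$\|g(\cdot-x-\mathrm ix')\|_1=e^{|x'|^2/(2\sigma^2)}.$$
Since $|\operatorname{Im}R_{\theta\pm\mathrm it}X|\le2\sinh t$ and $2\sinh^2t\le t(e^{2t}-1)$, we get
$$\|F(\theta\pm\mathrm it)\|_1\le\exp\big(t(e^{2t}-1)/\sigma^2\big).$$

Choose $t$ with $e^{2t}=1+k\sigma^2/2$. The right side is then $e^{kt/2}$, and
$$e^{kt/2}=(1+k\sigma^2/2)^{k/4}\ge\Lambda^{1/8}.$$
If $n\le\Lambda^{1/8}/8$, Lemma 10 shows that the two $n$-sample laws are within $1/2$ in total variation. Le Cam's two-point bound gives $R\ge c\epsilon$.

This proves Proposition 9 and completes the proof of Theorem 1. ∎

## 4. Proof of Theorem 2

Constants may now depend on $D$ and $\sigma$.

**Upper bounds.** Take $S=\mathbb R^D$, let $\mathcal G\subset W$ be an $\epsilon$-net of $W$, and output the accepted points. No PCA is needed.

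The counting bound (2) holds w.h.p. for centres in $B(0,3/2)$ and radii up to $1/4$, and its upper half is trivial for larger radii. This gives (5) with $r=1/k$ when $\operatorname{dist}(x,M)\le1/4$, and Lemma 4 then applies at $z_x$. When $\operatorname{dist}(x,M)>1/4$, that case of (5) is trivial, and (14) and (16) show that $x$ is rejected.

Under (M1), Lemmas 5–7 therefore apply unchanged after rescaling. They give local risk $C\epsilon$ whenever $n\ge a(k^d+v\Lambda^a)\log k$. This allows $k\asymp\log n/\log\log n$.

Without (M1), use $\kappa(t)=\sin(kt)/(kt)$ instead. It satisfies
$$|\kappa(t+\zeta)|\le \frac{Ce^{k|\zeta|}}{1+k|t+\zeta|}\qquad(t\in\mathbb R,\ \zeta\in\mathbb C).$$
So Lemma 5 holds for all real $y$, with $e^{C_0k|\zeta|}$ in place of $(1+|\zeta|)^{C_0k}$. Lemma 6 then holds with $e^{k^2\sigma^2}$ in place of $\Lambda$, by the argument in the first case of (11). Lemma 7 is unchanged, because (6) holds at all distances. This allows $k\asymp\sqrt{\log n}$.

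**Lower bound.** Let $U\sim N(0,I_d)$, fix a unit vector $e\in\mathbb R^{D-d}$, and put
$$X_\theta=\big(U,\ \epsilon\cos(k(U_1+\theta))\,e\big).$$
These laws satisfy the local assumptions. If $g_1$ is the density of $U$, the density of an observation is
$$F(\theta)(y)=\int g_1(u-\theta e_1)\,g(y'-u+\theta e_1)\,g(y''-\epsilon\cos(ku_1)e)\,du.$$
This function of $\theta$ is entire with period $2\pi/k$, and $\|F(\theta\pm\mathrm it)\|_1\le e^{Ct^2}$. Lemma 10 with $t=ck$ gives $\|F(0)-F(\pi/k)\|_1\le8e^{-ck^2/2}$. For $k=\lceil C\sqrt{\log n}\rceil$, the two $n$-sample laws are within $1/2$ in total variation.

The point $(0,\epsilon e)$ lies on the first manifold and is at distance at least $\epsilon$ from the second. So no set has local loss below $\epsilon/2$ for both. The minimax risk is therefore at least $c\epsilon\asymp(\log n)^{-\beta/2}$. ∎
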